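\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\COST}{\mathrm{COST}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Net}{\mathrm{Net}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\rr}{\textcircled{r}}

\title{History-Independent Consistent $k$-Median and $k$-Means Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In consistent clustering, points are inserted and deleted, and an algorithm has to keep a constant-factor approximate solution while changing few centers. For $k$-center, a constant number of changes per update is enough. For $k$-median and $k$-means, the best known bounds are $O(\log^2\Delta)$ amortized and $O(\log^3\Delta)$ in the worst case, where $\Delta$ is the aspect ratio. The algorithms that achieve them build each solution from the previous ones.

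We show that a constant number of changes suffices for $k$-median and $k$-means, even for an algorithm that remembers nothing. We give a randomized polynomial-time \emph{static} algorithm that works in every metric space and always returns a constant-factor approximation with at most $k$ centers. If it is run with the same seed on any two inputs that differ in one point, the outputs differ in $O(1)$ centers in expectation. Thus both problems have constant worst-case sensitivity, and rerunning the algorithm after each update is a history-independent dynamic algorithm with asymptotically optimal recourse. We also show that randomness is necessary: every deterministic constant-factor approximation that chooses input points as centers has sensitivity $\Omega(k)$.
\end{abstract}

\section{Introduction}

Given a finite set $P$ in a metric space $(\X,d)$, the $(k,z)$-clustering problem asks for a set $C$ of at most $k$ centers that minimizes $\sum_{p\in P}d(p,C)^z$. The cases $z=1$ and $z=2$ are $k$-median and $k$-means, and $k$-center is the limit $z\to\infty$. Data sets change, and moving a center can be expensive for whatever is built on top of the clustering. A dynamic algorithm is therefore judged by its \emph{recourse}, the number of centers that it adds or removes after an update.

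This question was first studied for insertions alone, where $k\cdot\mathrm{polylog}(n\Delta)$ changes suffice for $n$ points of aspect ratio $\Delta$ \cite{LV17,FLNS21}. With deletions, $\Omega(1)$ changes per update are unavoidable. {\L}\k{a}cki \rr{} Haeupler \rr{} Grunau \rr{} Rozho\v{n} \rr{} Jayaram \cite{LHGRJ24} asked whether any fully dynamic $k$-clustering algorithm can beat the trivial bound of $O(k)$. For $k$-center they obtained a constant approximation with constant worst-case recourse, and later work improved the constants and the running time \cite{FS25,BCFLP25,GS26}.

The sum objectives have been harder. Bhattacharya, Costa, Garg, Lattanzi and Parotsidis \cite{BCGLP24} gave an $O(1/\varepsilon)$-approximation for $k$-median with amortized recourse $\tilde O(k^\varepsilon)$. Bhattacharya, Costa and Farokhnejad \cite{BCF25} reduced the amortized recourse to $O(\log^2\Delta)$ at a constant ratio, and Fan \cite{Fan26} recently obtained $O(\log^3\Delta)$ in the worst case. This leaves a first question.

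\begin{mdframed}\centering
\emph{Do $k$-median and $k$-means admit a constant approximation with constant recourse?}
\end{mdframed}

The authors of \cite{LHGRJ24} view recourse as a way to measure how smoothly the approximate solutions depend on the data. The algorithms above for $k$-median measure this only along one sequence of updates: they keep old centers while these remain usable, so their output depends on the past. The strongest form of smoothness would assign a solution to \emph{every} input, so that neighboring inputs receive neighboring solutions. This is low \emph{worst-case sensitivity} \cite{VY21,YZ21}. In the dynamic setting it makes the centers \emph{history independent} \cite{NT01}. Deleted points then leave no trace in the output, and two parties with nearly the same data find nearly the same centers without communicating.

Earlier work on the sensitivity of these objectives concerns the deletion of a \emph{random} point \cite{YI22,LHBP25}. We know of no constant approximation for $k$-median or $k$-means with worst-case sensitivity $o(k)$. This is the second question.

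\begin{mdframed}\centering
\emph{Can one choose good centers, from the current data alone, so that no single point\\ influences more than a constant number of them?}
\end{mdframed}

We answer both questions positively, with the number of changed centers measured in expectation.

\begin{theorem}\label{thm:main}
For every fixed $z\ge1$ there is a randomized polynomial-time algorithm for metric $(k,z)$-clustering that always returns an $O(1)$-approximate set of at most $k$ input points. When it is run with the same seed on two inputs that differ in one point, or with two consecutive values of $k$, the outputs differ in $O(1)$ centers in expectation.
\end{theorem}

The constants depend only on $z$, and not on $k$, the number of points, or the metric. Running the algorithm after every update, always with the same seed, gives the following.

\begin{corollary}\label{cor:dyn}
There is a history-independent fully dynamic algorithm for $k$-median and $k$-means that is $O(1)$-approximate at all times. Against an oblivious adversary, every single update has expected recourse $O(1)$.
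\end{corollary}

Our second result shows that the expectation cannot be removed.

\begin{theorem}\label{thm:lower}
For every $k$ there is a finite metric space with the following property. Let $C(\cdot)$ be any map that assigns to each point set $P$ an $\alpha$-approximate $(k,z)$-clustering $C(P)\subseteq P$ with at most $k$ centers. Then there are $P,P'$ with $|P\sd P'|=1$ and
\[|C(P)\sd C(P')|\ge \frac{k}{4(2\alpha)^{1/z}}.\]
For $k$-center the same holds with the bound $k/(4\alpha)$.
\end{theorem}

So the optimal sensitivity of a constant approximation is $\Theta(1)$ with randomness and $\Theta(k)$ without it. In particular, the deterministic algorithm of \cite{LHGRJ24} cannot avoid depending on the past. The theorem also explains the oblivious adversary in Corollary~\ref{cor:dyn}. Once the seed is fixed, a history-independent algorithm is a deterministic map, and an adaptive adversary can search for a bad update and repeat it forever.

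Our results concern recourse and not speed. The algorithms of \cite{BCF25,Fan26} have update time $\tilde O(k)$, and the recourse bound of \cite{Fan26} holds in every execution. We claim neither property, and we have not optimized any constant.

\paragraph{Earlier ideas that we use.}
Our source of stability is the theorem of Censor-Hillel, Haramaty and Karnin \cite{CHK16} on random greedy independent sets, which was applied to $k$-center in \cite{BCFLP25}. Tying the radius of a ball to the number of points in it goes back to Mettu and Plaxton \cite{MP03}. Czumaj et al.\ \cite{CGJKV24} open facilities by combining independent sampling with a rule that selects the first point of a ball. The observation that good solutions agree on their well-separated clusters, and that other centers are cheap to remove, is from \cite{FLNS21} and is central in \cite{BCF25,Fan26}. The last of these also uses a measure of removable centers that changes slowly under updates. Our linear program is a relaxation from \cite{PW07,ABCKVW15}, and we round it as in \cite{CGTS02}. The lower bound uses Ramsey's theorem in the manner of \cite{NS95,YZ21}. The new parts are a stable way to certify that a cluster is heavy, a stable price for a center, and a repair step that makes the approximation guarantee unconditional.

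\paragraph{Roadmap.}
Section~\ref{sec:overview} describes the algorithm informally. Section~\ref{sec:formal} proves Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Technical Overview}\label{sec:overview}

We begin with a basic algorithm that is stable but neither accurate enough nor within the budget of $k$ centers. We then remove these two defects.

\subsection{Basic algorithm}

Suppose that we are given a \emph{price} $\lambda$ for a center. A group of $2^i$ points then deserves a center within distance $R_i=(\lambda/2^i)^{1/z}$. The usual way to find such groups is to count the points in balls, but counting is unstable. If many points are at distance $2$ from each other and we insert a hub at distance $1$ from all of them, then every ball of radius $1.5$ changes.

Two operations are stable. One is to compute a net greedily in random order: an insertion changes $O(1)$ net points in expectation. The other is to inspect \emph{disjoint} balls around the net points, since a new point lies in at most one of them. We only ever measure the size of a group in these two ways.

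For each $i$, sample the points at rate $2^{-i}$ and call the sample \emph{class} $i$. Compute a net of class $i$ at radius $R_i$, and drop a net point if a point of a higher class lies within $R_i/3$ of it. We call this \emph{pruning}. A new point joins class $i$ with probability $2^{-i}$, so the expected number of changes is a convergent series. The surviving points are well separated, which implies that there are only $k+O(\OPT/\lambda)$ of them in expectation. Every optimal cluster pays, in expectation, $O(\lambda)$ on top of a constant times its optimal cost.

\subsection{Promotion}

We cannot afford $\lambda$ for each of the $k$ clusters, because $\lambda$ may be a constant fraction of $\OPT$. A cluster that is tight and far from the others must get its own center. Sampling does not ensure this: it underestimates the size of a cluster by a factor $u$ with probability $e^{-\Theta(u)}$, so some clusters are underestimated by a factor of about $\log k$.

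We therefore let points be \emph{promoted}. For $\ell<i$, take a net of the sample of rate $2^{-\ell}$ at radius $R_i$. A net point joins class $i$ if a small ball around it really contains about $2^i$ points and yet contains no point of a sparser sample. These balls are disjoint. The second condition is exponentially unlikely when $\ell\ll i$, so class $i$ still changes by only $O(2^{-i})$ points in expectation.

After promotion and pruning, a tight and isolated cluster is represented by its \emph{top point}, the one that appears in the sparsest sample, unless that point is an outlier of the cluster. The top point is uniformly random in the cluster, and it does not depend on $\lambda$.

\subsection{The price and our algorithm}

Ideally we would take $\lambda$ to be a small multiple of $\lambda^*=\min_{j\le k}\OPT_j/(k+1-j)$. Write the minimizer as $j=k+1-T$. At this price only $O(\OPT/\lambda)$ optimal clusters fail to be tight and isolated, since otherwise merging them would give a smaller ratio. So the pruned set $S$ has cost $O(\OPT)$ in expectation.

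\paragraph{At most $k$ centers.}
Prune $S$ again, with all radii multiplied by a large constant. Some solution has $k+1-T$ centers and cost $T\lambda^*$, and comparing with it shows that the result $A$ has at most $k+O(1)$ points in expectation. We keep $A$ and fill it up to $k$ points from $S$. This drops $O(\OPT/\lambda)$ points of $S$, at a cost of $O(\lambda)$ each.

\paragraph{Constant sensitivity.}
The price depends on the input. However, one update changes it by a factor of $1+O(1/T)$. After rounding it to a randomly shifted grid, it changes with probability $O(1/T)$. When it does change, both outputs consist of the top points of the same clusters, up to $O(T)$ exceptions. The expected effect is therefore $O(1)$. To have a price that is both computable and slowly changing, we replace $\OPT_j$ by the value of a symmetric linear program.

\paragraph{Constant approximation.}
So far the bounds on size and cost hold only in expectation. Both are controlled by sums of independent random variables, and such a sum falls below a constant times its mean once we delete its $O(1)$ largest terms, in expectation. Hence an expected $O(1)$ further changes make the solution feasible and $O(1)$-approximate. Since there are so few of them, these changes need not be stable.

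\section{Formal proof}\label{sec:formal}

We prove the following precise form of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:tech}
For every $z\ge1$ there are constants $\alpha,s$ and a randomized algorithm $\ALG$, running in expected polynomial time, with the following properties in every metric space $(\X,d)$. For every finite $P\subseteq\X$ and $k\ge1$, with probability one,
\[\ALG(P,k)\subseteq P,\qquad |\ALG(P,k)|\le k,\qquad \COST(P,\ALG(P,k))\le\alpha\cdot\OPT_k(P).\]
For all finite $P,P'\subseteq\X$ and $k,k'\ge1$, two runs with the same seed satisfy
\[\E\,|\ALG(P,k)\sd\ALG(P',k')|\le s\cdot\bigl(|P\sd P'|+|k-k'|\bigr).\]
\end{theorem}

The algorithm reads only distances between points of $P$, while $\OPT_k$ allows centers anywhere in $\X$. Distinct points may be at distance zero, so multisets are covered. For the running time, we assume that the numbers $d(p,q)^z$ are rational and that uniform random reals are available.

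Section~\ref{sec:notation} fixes notation and the seed. Section~\ref{sec:price} defines the price. Section~\ref{sec:alg} gives the four steps of the algorithm, and Section~\ref{sec:finish} combines them.

\subsection{Basic notation}\label{sec:notation}

Constants in $O(\cdot)$ depend only on $z$. We write $x^+=\max(x,0)$, $B_P(p,r)=\{q\in P:d(p,q)\le r\}$, and
\[\COST(P,C)=\sum_{p\in P}d(p,C)^z,\qquad \OPT_k(P)=\inf_{C\subseteq\X,\ |C|\le k}\COST(P,C).\]
We fix a total order on $\X$ and use it to break all ties. Instances $(P,k)$ and $(P',k')$ are \emph{adjacent} if $|P\sd P'|+|k-k'|=1$.

\paragraph{The seed.}
The seed consists of the following independent random variables:
\begin{itemize}
\item a shift $\xi$, uniform in $[0,1)$;
\item for each $i\ge0$, a threshold $\theta_i$, uniform in $\{2^i+1,\dots,2^{i+1}\}$;
\item for each point $p$ and each $\ell\ge0$, a bit $b_\ell(p)$ that equals $1$ with probability $2^{-\ell}$, and two priorities $\sigma_\ell(p),\tau_\ell(p)$, uniform in $[0,1]$.
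\end{itemize}
Let $Q_\ell=\{p\in P:b_\ell(p)=1\}$, so that $Q_0=P$. The \emph{level} of $p$ is the largest $\ell$ with $b_\ell(p)=1$. It exceeds $\ell$ with probability at most $2^{-\ell}$.

Let $V$ be a finite nonempty set and let $L$ be the highest level in $V$. The \emph{top point} of $V$ is the point of level $L$ with the smallest $\sigma_L$. By symmetry, it is uniform in $V$ and independent of $L$. Since $\Pr[L\le\ell]\le\exp(-|V|/2^{\ell+1})$,
\begin{equation}\label{eq:luck}
\E\bigl[|V|/2^{L}\bigr]\le\sum_{\ell\ge0}\frac{|V|}{2^\ell}\exp\Bigl(-\frac{|V|}{2^{\ell+1}}\Bigr)=O(1).
\end{equation}

\paragraph{Nets.}
To compute $\Net(V,r,\sigma)$, scan $V$ by increasing $\sigma$ and keep each point that is at distance more than $r$ from all points kept before it. Net points are more than $r$ apart, and every point of $V$ is within $r$ of one of them. We use one external result.

\begin{theorem}[\cite{CHK16}]
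Let $y$ be a vertex of a graph $G$. Compute the greedy maximal independent sets of $G$ and of $G-y$ in the same uniformly random order. The expected number of vertices other than $y$ on which they differ is at most $1$.
\end{theorem}

Adding and removing points one at a time, we get for fixed $V,V'$ and independent uniform priorities
\begin{equation}\label{eq:net}
\E\,|\Net(V,r,\sigma)\sd\Net(V',r,\sigma)|\le2|V\sd V'|.
\end{equation}

We also need two elementary facts.

\begin{lemma}\label{lem:half}
Let $U$ be a finite set of at least two points, and let $\nu(q)$ be the nearest other point of $U$ to $q$. Every $U'\subseteq U$ has a subset $U''$ with $|U''|\ge|U'|/2$ such that $\nu(q)\notin U''$ for all $q\in U''$.
\end{lemma}
\begin{proof}
Ties are broken by a fixed order, so the edges $\{q,\nu(q)\}$ form a forest. Color it properly with two colors and take the larger color class within $U'$.
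\end{proof}

\begin{lemma}[Trimming]\label{lem:trim}
Let $Y_1,\dots,Y_n$ be independent and nonnegative with $\sum_j\E Y_j\le M$, where $M>0$. Let $m$ be the least number of terms whose deletion leaves a sum of at most $4M$. Then $\E m\le3$.
\end{lemma}
\begin{proof}
Fix an integer $t\ge1$ and let $a=4M/t$. Suppose that $m>t$. Either at least $t$ terms are at least $a$, or the terms that remain after deleting the $t$ largest are all below $a$ and sum to more than $4M$. In both cases $\Sigma:=\sum_j\min(Y_j/a,1)\ge t$. As $e^u\le1+(e-1)u$ on $[0,1]$, we have $\E e^{\Sigma}\le e^{(e-1)t/4}$. Markov's inequality gives $\Pr[m>t]\le e^{-t/2}$, and so $\E m\le\sum_{t\ge0}e^{-t/2}\le3$.
\end{proof}

\subsection{The price of a center}\label{sec:price}

\paragraph{A symmetric relaxation.}
For an integer $j\ge1$, let $v_j(P)$ be the minimum of $\sum_{p,q\in P}x_{pq}\,d(p,q)^z$ subject to
\[x_{pq}=x_{qp},\qquad 0\le x_{pq}\le x_{qq},\qquad \sum_{q}x_{pq}=1,\qquad \sum_{q}x_{qq}\le j,\]
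with $v_j(\emptyset)=0$. The symmetry constraint is what makes part (c) below true: it prevents one hub from serving many points.

\begin{lemma}\label{lem:lp}
\begin{enumerate}
\item[(a)] $v_j(P)\le2^z\,\COST(P,K)$ for every $K\subseteq\X$ with $1\le|K|\le j$.
\item[(b)] One can compute, deterministically and in polynomial time, a set $H_j(P)\subseteq P$ of at most $j$ points with $\COST(P,H_j(P))=O(v_j(P))$.
\item[(c)] If $|P\sd P'|=1$, then $v_{j+1}(P')\le v_j(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Partition $P$ by nearest center. Set $x_{pq}=1/w$ if $p$ and $q$ lie in a common part of size $w$, and $x_{pq}=0$ otherwise. This is feasible, and within a part $d(p,q)^z\le2^{z-1}(d(p,K)^z+d(q,K)^z)$.

(b) Let $x$ be optimal and put $v=v_j(P)$, $\phi_p=\sum_qx_{pq}d(p,q)^z$ and $r_p=(2\phi_p)^{1/z}$. Scan $P$ by nondecreasing $r_p$, starting from $U=\emptyset$. If some $q\in U$ is within $4r_p$ of $p$, attach $p$ to $q$. Otherwise add $p$ to $U$ and attach it to itself. Moving all points to where they are attached costs $O(v)$. If $n_q$ points are attached to $q$, then $\sum_{q\in U}n_q\phi_q\le v$. If $|U|\le j$, we are done.

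Otherwise let $t=|U|-j$. For $q\in U$ let $\delta_q=d(q,U\setminus\{q\})$, which exceeds $4r_q$. Let $m_q$ be the sum of $x_{qp}$ over all $p$ with $d(q,p)\ge\delta_q/2$. Then $m_q(\delta_q/2)^z\le\phi_q$, and hence $m_q\le1/2$. The open balls of radius $\delta_q/2$ around the points $q\in U$ are disjoint and $x_{qp}\le x_{pp}$, so $\sum_q(1-m_q)\le j$.

Thus the numbers $2m_q$ lie in $[0,1]$ and sum to at least $2t$. It follows that the $2t$ smallest of the values $n_q\delta_q^z$ sum to at most $\sum_q2m_qn_q\delta_q^z\le2^{z+1}v$. By Lemma~\ref{lem:half}, we can delete $t$ of these $2t$ points from $U$ and keep their nearest neighbors. The remaining $j$ points have cost $O(v)$.

(c) If $P'=P\cup\{y\}$, extend an optimal solution by $x_{yy}=1$ and zeros. If $P'=P\setminus\{y\}$, delete the row and column of $y$, and add $x_{py}$ to $x_{pp}$ for every $p\in P'$. The cost does not increase, the first three constraints are preserved, and the trace grows by at most $\sum_px_{py}=1$.
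\end{proof}

\begin{definition}[Price]
For an instance $(P,k)$ let
\[\lambda^*=\min_{1\le j\le k}\frac{v_j(P)}{k+1-j},\]
and let $T\ge1$ be such that the minimum is attained at $j=k+1-T$. The instance is \emph{trivial} if $\lambda^*=0$. Otherwise its \emph{price} $\lambda$ is the largest number of the form $2^{m+\xi}$, $m\in\mathbb Z$, that is at most $\lambda^*/80^z$. We put $R_i=(\lambda/2^i)^{1/z}$.
\end{definition}

Since $v_j(P)$ is nonincreasing in $j$, an instance is trivial exactly when $v_k(P)=0$. In general,
\begin{equation}\label{eq:T}
v_k(P)\le v_{k+1-T}(P)=T\lambda^*.
\end{equation}

\begin{lemma}[The price changes rarely]\label{lem:price}
Let $(P,k)$ and $(P',k')$ be adjacent, with parameters $\lambda^*,T,\lambda$ and $\lambda'^*,T',\lambda'$. If $0<\lambda^*\le\lambda'^*$, then $\Pr[\lambda\ne\lambda']\le2/T$.
\end{lemma}
\begin{proof}
We may assume $T\ge2$, so that $j=k+1-T\le k-1$. If $k'=k$, then Lemma~\ref{lem:lp}(c) gives $\lambda'^*\le v_{j+1}(P')/(k-j)\le v_j(P)/(T-1)$. If $P'=P$, then $j\le k'$ and $\lambda'^*\le v_j(P)/(k'+1-j)\le v_j(P)/(T-1)$. In both cases $\lambda'^*/\lambda^*\le T/(T-1)$. The shifted grid separates the two values with probability at most $\log_2\frac{T}{T-1}\le2/T$.
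\end{proof}

\paragraph{Good clusters.}
Until Section~\ref{sec:finish} we fix $\xi$ and consider a nontrivial instance. All probabilities are over the rest of the seed.

A \emph{reference} is a nonempty set $K\subseteq\X$ of at most $k+1$ centers that does not depend on the rest of the seed. We assign each point of $P$ to its nearest center and discard the centers that receive no point. For $c\in K$, let $P_c$ be its cluster, let $f_c$ be the top point of $P_c$, and put
\[w_c=|P_c|,\qquad \kappa_c=\sum_{p\in P_c}d(p,c)^z,\qquad \rho_c=(\lambda/w_c)^{1/z}.\]
The \emph{core} of $c$ consists of the points of $P_c$ within distance $\rho_c/100$ of $c$. By Markov's inequality, at most a $100^z\kappa_c/\lambda$ fraction of $P_c$ lies outside the core.

\begin{definition}
A center $c\in K$ is \emph{good} if $\kappa_c\le\lambda/(8\cdot100^z)$ and no other center of $K$ is within distance $20\rho_c$ of $c$. It is \emph{regular} if it is good and $f_c$ lies in its core.
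\end{definition}

If $c$ is good, then $B_P(c,10\rho_c)\subseteq P_c$, and at most $w_c/8$ points of $P_c$ lie outside the core.

\begin{lemma}\label{lem:irregular}
The expected number of centers of $K$ that are not regular is $O(\COST(P,K)/\lambda)$.
\end{lemma}
\begin{proof}
Only $O(\COST(P,K)/\lambda)$ centers violate the bound on $\kappa_c$. Since $f_c$ is uniform in $P_c$, it misses the core with probability at most $100^z\kappa_c/\lambda$, and these probabilities have the required sum.

It remains to count the centers $c$ that have another center within $20\rho_c$. Suppose there is at least one. By Lemma~\ref{lem:half}, we can delete $t\ge1$ of them, at least half, and keep their nearest neighbors. What remains has between $1$ and $k+1-t$ centers, and its cost is at most $2^{z-1}(\COST(P,K)+t\cdot20^z\lambda)$. By the definition of $\lambda^*$ and Lemma~\ref{lem:lp}(a),
\[t\lambda^*\le v_{k+1-t}(P)\le2^{2z-1}\COST(P,K)+\tfrac12t\cdot80^z\lambda\le2^{2z-1}\COST(P,K)+\tfrac12t\lambda^*.\]
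Hence $t\le4^z\,\COST(P,K)/\lambda^*$.
\end{proof}

\subsection{Algorithm}\label{sec:alg}

The algorithm works with \emph{families} $Z=(Z_i)_{i\ge0}$ of subsets of $P$, only finitely many of which are nonempty. We call $Z_i$ \emph{class} $i$. A point may belong to several classes.

\subsubsection{Pruning}

\begin{algorithm}[H]
\caption{$\textsc{Prune}(Z,\gamma,\sigma)$}
For every $i\ge0$:
\begin{enumerate}
\item Let $N_i=\Net(Z_i,\gamma R_i,\sigma_i)$.
\item Let $W_i$ be the set of $p\in N_i$ such that $B_P(p,\gamma R_i/3)$ contains no point of $\bigcup_{j>i}Z_j$.
\end{enumerate}
Return $W=(W_i)_{i\ge0}$.
\end{algorithm}

\begin{lemma}[Pruning Lemma]\label{lem:prune}
Let $W=\textsc{Prune}(Z,\gamma,\sigma)$.
\begin{enumerate}
\item[(a)] If $p\in W_i$, $q\in W_j$, $i\le j$ and $(p,i)\ne(q,j)$, then $d(p,q)>\gamma R_i/3$.
\item[(b)] Every point of $Z_i$ is within distance $3z\gamma R_i$ of $\bigcup_{j\ge i}W_j$.
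\item[(c)] Let $W'=\textsc{Prune}(Z',\gamma,\sigma)$, with the same price. Suppose that, for every $i$, the priorities $\sigma_i$ are independent of $(Z_i,Z_i')$ and $\E|Z_i\sd Z'_i|\le a2^{-i}$. Then $\E|W_i\sd W'_i|\le3a2^{-i}$ for every $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from step 1 if $i=j$, and from step 2 if $i<j$.

For (b), a point of $Z_i$ is within $\gamma R_i$ of a point of $N_i$. That point is either in $W_i$ or within $\gamma R_i/3$ of a point of a higher class, from which we continue. The total distance is at most $\frac43\gamma\sum_{j\ge i}R_j\le3z\gamma R_i$, because $1-2^{-1/z}\ge1/(2z)$.

For (c), inequality \eqref{eq:net} gives $\E|N_i\sd N'_i|\le2a2^{-i}$. A point $p\in N_i\cap N_i'$ can lie in $W_i\sd W'_i$ only if some point of $\bigcup_{j>i}(Z_j\sd Z'_j)$ is within $\gamma R_i/3$ of $p$. These balls are disjoint for distinct $p$. So the expected number of such $p$ is at most $\sum_{j>i}a2^{-j}=a2^{-i}$.
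\end{proof}

\subsubsection{Promotion}

\begin{algorithm}[H]
\caption{$\textsc{Promote}(P)$}
For all $0\le\ell<i$, a point $p\in\Net(Q_\ell,R_i,\sigma_\ell)$ is \emph{promoted from $\ell$ to $i$} if
\begin{enumerate}
\item[(P1)] $|B_P(p,R_i/9)|\ge\theta_i$, and
\item[(P2)] no point of $B_P(p,R_i/3)$ has level greater than $\ell$.
\end{enumerate}
Return the family $Z$ in which $Z_i$ consists of $Q_i$ and all points promoted to $i$.
\end{algorithm}

Promotion to $i$ requires $2^i<|P|$, so only finitely many classes are nonempty. Note also that $Z_i$ does not depend on $\sigma_i$.

\begin{lemma}[Promotion Lemma]\label{lem:promote}
Let $P'=P\cup\{y\}$, and let $Z,Z'$ be the families computed for $P,P'$ with the same price. Then $\E|Z_i\sd Z'_i|=O(2^{-i})$ for every $i$.
\end{lemma}
\begin{proof}
The samples $Q_i$ differ by $2^{-i}$ points in expectation. Fix $\ell<i$, and let $N,N'$ be the two nets used for promotion from $\ell$ to $i$. They coincide unless $b_\ell(y)=1$, so $\E|N\sd N'|\le2\cdot2^{-\ell}$ by \eqref{eq:net}.

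Condition on $b_\ell$ and $\sigma_\ell$, which determine $N$ and $N'$. Condition (P2) implies that $b_{\ell+1}$ vanishes on the whole ball. So if the ball has at least $2^i$ points, (P2) holds with probability at most $\eta:=\exp(-2^{i-\ell-1})$. In particular, any given net point is promoted with probability at most $\eta$, in either input. The points of $N\sd N'$ thus contribute at most $2\cdot2^{-\ell}\eta$ changes in expectation.

At most one point $p\in N\cap N'$ is within $R_i/3$ of $y$. All other points of $N\cap N'$ are treated identically in the two inputs. For $p$ there are two possibilities.
\begin{itemize}
\item It is promoted in $P$ only. Then $y$ has level greater than $\ell$. This is independent of the promotion in $P$, so the probability is at most $2^{-\ell}\eta$.
\item It is promoted in $P'$ only. Then (P2) holds in $P$, and $\theta_i=|B_P(p,R_i/9)|+1$. The latter is possible only if this ball has at least $2^i$ points, so the probability is at most $2^{-i}\eta$.
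\end{itemize}
The total for $\ell$ is at most $4\cdot2^{-\ell}\eta$. Summing over $m=i-\ell\ge1$ gives at most $4\cdot2^{-i}\sum_{m\ge1}2^m\exp(-2^{m-1})=O(2^{-i})$.
\end{proof}

\subsubsection{The draft solution}

Let $\Gamma\ge1$ be a constant, chosen in Lemma~\ref{lem:A}.

\begin{algorithm}[H]
\caption{$\textsc{Draft}(P,k)$}
\begin{enumerate}
\item Compute the price, and let $Z=\textsc{Promote}(P)$.
\item Let $(S_i)_i=\textsc{Prune}(Z,1,\sigma)$ and $S=\bigcup_iS_i$.
\item Let $(A_i)_i=\textsc{Prune}((S_i)_i,\Gamma,\tau)$ and $A=\bigcup_iA_i$.
\item Return the set $D$ that consists of $A$ and the first $(k-|A|)^+$ points of $S\setminus A$ in the order of $\X$ (all of them, if there are fewer).
\end{enumerate}
\end{algorithm}

By construction,
\begin{equation}\label{eq:D}
A\subseteq D\subseteq S,\qquad |D|\le\max(k,|A|),\qquad |S\setminus D|\le(|S|-k)^+.
\end{equation}
Applying Lemma~\ref{lem:prune}(b) twice, we also get
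\begin{equation}\label{eq:cover}
d(p,D)^z\le a_1\lambda/2^i\quad\text{for all }p\in Z_i,\qquad\text{where }a_1=(3z(1+\Gamma))^z.
\end{equation}

We first bound the sizes of $S$ and $A$. It is essential that $|K|$ appears with coefficient one.

\begin{lemma}[Size Lemma]\label{lem:size}
Let $(W,\gamma)$ be $(S,1)$ or $(A,\Gamma)$. For a reference $K$, put $\mu=(18/\gamma)^z\,\COST(P,K)/\lambda$. Then
\[\E\bigl[(|W|-|K|-3\mu)^+\bigr]\le1/4.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:prune}(a), each point of $W$ lies in exactly one $W_i$, and $W_i\subseteq Z_i$. Call $p\in W_i$ \emph{near} if $d(p,K)\le\gamma R_i/6$, and \emph{far} otherwise. By Lemma~\ref{lem:prune}(a) again, two near points cannot have the same nearest center. So at most $|K|$ points are near.

Let $p\in W_i$ be far and promoted to $i$. The ball $B_P(p,R_i/9)$ has more than $2^i$ points. Each of them is at distance at least $\gamma R_i/6-R_i/9\ge\gamma R_i/18$ from $K$, so the ball contributes at least $(\gamma/18)^z\lambda$ to $\COST(P,K)$. These balls are disjoint by Lemma~\ref{lem:prune}(a). Hence there are at most $\mu$ such points.

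Every other far point $p$ has $b_i(p)=1$ for some $i$ with $2^{-i}<(6d(p,K)/\gamma)^z/\lambda$. Let $J$ be the number of points of $P$ with this property. A given point has it with probability at most $2(6d(p,K)/\gamma)^z/\lambda$, independently of the others. So $\mathrm{Var}\,J\le\E J\le\mu$.

We have shown that $|W|\le|K|+\mu+J$. If $\mu=0$, then $J=0$. Otherwise $(J-2\mu)^+\le(J-\E J-\mu)^+\le(J-\E J)^2/(4\mu)$, and the claim follows by taking expectations.
\end{proof}

\begin{lemma}\label{lem:A}
If $\Gamma$ is large enough in terms of $z$, then $\E[(|A|-k)^+]\le5/4$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:size} with $K=H_{k+1-T}(P)$. By \eqref{eq:T}, its cost is $O(T\lambda^*)=O(T\lambda)$. So $3\mu\le T$ for a suitable $\Gamma$, and then $|K|+3\mu\le k+1$.
\end{proof}

The next lemma is the reason for promotion. Its conclusion is deterministic.

\begin{lemma}[Regular clusters keep their top point]\label{lem:regular}
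If $c$ is a regular center of a reference, then $f_c\in S_i$ for some $i$ with $2^i>w_c/8$.
\end{lemma}
\begin{proof}
We drop the subscript $c$. Let $\ell$ be the level of $f$, and let $h\ge0$ be the least integer with $2^h>w/8$. Then $R_h<8\rho$. As $d(f,c)\le\rho/100$ and $c$ is good,
\begin{equation}\label{eq:zone}
B_P\bigl(f,\tfrac{10}{9}R_h\bigr)\subseteq B_P(c,10\rho)\subseteq P_c.
\end{equation}
Every point of $Q_\ell\cap P_c$ other than $f$ has level exactly $\ell$, and so has a larger $\sigma_\ell$ than $f$. Therefore
\begin{equation}\label{eq:innet}
f\in\Net(Q_\ell,R_j,\sigma_\ell)\quad\text{for all }j\ge h.
\end{equation}

\textbf{The point $f$ lies in a class $i\ge\max(h,\ell)$.} If $\ell\ge h$, this holds because $f\in Q_\ell$. Otherwise $h\ge1$, so $\theta_h\le2^{h+1}\le w/2$ and $R_h\ge\rho$. The core has diameter at most $\rho/50$, so $B_P(f,R_h/9)$ contains it, which gives (P1). Condition (P2) follows from \eqref{eq:zone}. By \eqref{eq:innet}, $f$ is promoted from $\ell$ to $h$.

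\textbf{No point $p\ne f$ within distance $R_h$ of $f$ is promoted to a class $j\ge h$.} Suppose that $p$ is promoted from $\ell'$ to $j$. By \eqref{eq:zone}, the ball $B_P(p,R_j/9)$ lies in $P_c$. It has more than $2^j>w/8$ points, so it meets the core. Moreover $2^j<w$, so $R_j>\rho$. Hence $d(p,f)\le R_j/9+\rho/50\le R_j/3$, and (P2) gives $\ell\le\ell'$. On the other hand $p\in P_c\cap Q_{\ell'}$, so $\ell'\le\ell$. Now $p$ and $f$ both belong to $\Net(Q_\ell,R_j,\sigma_\ell)$ by \eqref{eq:innet}, which is impossible at distance at most $R_j$.

\textbf{The point $f$ survives pruning.} Let $i\ge\max(h,\ell)$ be the highest class that contains $f$. Consider a point $p\ne f$ that is within $R_i$ of $f$ and lies in a class $j\ge i$. By the previous step and \eqref{eq:zone}, $p\in Q_j\cap P_c$. So $j\le\ell\le i\le j$, all three are equal, and $\sigma_i(p)>\sigma_i(f)$. Thus $f$ passes both steps of \textsc{Prune} in class $i$.
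\end{proof}

It follows that the draft is close to a set that does not depend on the price.

\begin{lemma}\label{lem:close}
Let $K$ be a reference and $F=\{f_c:c\in K\}$. Then $\E|D\sd F|=O(1+\COST(P,K)/\lambda)$.
\end{lemma}
\begin{proof}
We have $|F|=|K|\le k+1$. Put $X=(|S|-|K|)^+$. Then $|S\setminus F|\le X+|F\setminus S|$, and $|S\setminus D|\le X+1$ by \eqref{eq:D}. Hence $|D\sd F|\le2X+2|F\setminus S|+1$. Lemma~\ref{lem:size} bounds $\E X$, and Lemmas~\ref{lem:irregular} and~\ref{lem:regular} bound $\E|F\setminus S|$.
\end{proof}

\subsubsection{Repair}

Let $\beta$ be a constant, chosen in the proof of Lemma~\ref{lem:repair}.

\begin{algorithm}[H]
\caption{$\textsc{Repair}(P,k,D)$}
\begin{enumerate}
\item Let $H=H_k(P)$, with clusters $P_c$ for $c\in H$. Sort the clusters by decreasing $\COST(P_c,D)$.
\item Let $m$ be the least number such that the sum of $\COST(P_c,D)$ over all but the first $m$ clusters is at most $\beta\cdot\COST(P,H)$. Obtain $D^+$ by adding the centers of the first $m$ clusters to $D$.
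\item If $|D^+|\le k$, return $C=D^+$. Otherwise return a set $C$ of $k$ points of $D^+$ that includes, for each $c\in H$, the point of $D^+$ nearest to $c$.
\end{enumerate}
\end{algorithm}

\begin{lemma}[Repair Lemma]\label{lem:repair}
The output always satisfies $|C|\le k$ and $\COST(P,C)=O(\OPT_k(P))$. Moreover, $\E|C\sd D|=O(1)$.
\end{lemma}
\begin{proof}
Write $\kappa=\COST(P,H)$. By Lemma~\ref{lem:lp}, $0<\kappa=O(\OPT_k(P))$.

\textbf{Cost.} Step 2 ensures that $\COST(P,D^+)\le(\beta+1)\kappa$. For $p\in P_c$, step 3 ensures that
\[d(p,C)\le d(p,c)+d(c,D^+)\le2d(p,c)+d(p,D^+).\]
So $\COST(P,C)=O(\kappa)$.

\textbf{Number of changes.} By \eqref{eq:D}, $|C\sd D|\le2m+(|A|-k)^+$. In view of Lemma~\ref{lem:A}, it suffices to show that $\E m=O(1)$. We use $H$ as the reference. For each $c\in H$, the triangle inequality gives
\[\COST(P_c,D)\le3^{z-1}\bigl(\kappa_c+w_c\,d(c,f_c)^z+w_c\,d(f_c,D)^z\bigr).\]
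Let $L_c$ be the level of $f_c$. If $c$ is not regular, we apply \eqref{eq:cover} with $i=L_c$ to the last term. If $c$ is regular, then either $f_c\in D$ and the last term vanishes, or $f_c\in S\setminus D$ and the last term is at most $8a_1\lambda$, by Lemma~\ref{lem:regular} and \eqref{eq:cover}. Therefore
\begin{equation}\label{eq:cluster}
\COST(P_c,D)\le3^{z-1}\bigl(Y_c+8a_1\lambda\cdot\mathbf 1[f_c\in S\setminus D]\bigr),
\end{equation}
where
\[Y_c=\kappa_c+w_c\,d(c,f_c)^z+a_1\lambda\,\frac{w_c}{2^{L_c}}\cdot\mathbf 1[c\text{ is not regular}].\]

The variable $Y_c$ depends only on the bits and priorities of the points of $P_c$, so these variables are independent. Since $f_c$ is uniform in $P_c$ and independent of $L_c$, inequality \eqref{eq:luck} gives $\E Y_c\le2\kappa_c+O(\lambda)\Pr[c\text{ is not regular}]$. By Lemma~\ref{lem:irregular}, $\sum_c\E Y_c\le a_2\kappa$ for a constant $a_2$. By Lemma~\ref{lem:trim}, we can set aside at most $3$ clusters in expectation so that the remaining $Y_c$ sum to at most $4a_2\kappa$.

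Next, $|S\setminus D|\le(|S|-|H|)^+$ by \eqref{eq:D}. Let $\mu=18^z\kappa/\lambda$. By Lemma~\ref{lem:size}, we can set aside at most $5/4$ further clusters in expectation so that at most $3\mu$ of the remaining ones have $f_c\in S\setminus D$.

By \eqref{eq:cluster}, the clusters that were not set aside have total cost at most $\beta\kappa$, where $\beta:=3^{z-1}(4a_2+24\cdot18^za_1)$. Step 2 achieves this bound by setting aside as few clusters as possible. Hence $\E m\le3+5/4$.
\end{proof}

\subsection{Finishing the proof of the main theorem}\label{sec:finish}

On a nontrivial instance, $\ALG$ computes $D=\textsc{Draft}(P,k)$ and returns $\textsc{Repair}(P,k,D)$. On a trivial instance, $H_k(P)$ has cost zero, so $P$ splits into at most $k$ groups of points at mutual distance zero. In that case $\ALG$ returns the top point of each group, and we let $D$ denote this set.

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
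Feasibility and the approximation ratio follow from Lemma~\ref{lem:repair}. The algorithm solves $O(|P|)$ linear programs and handles $O(\log(|P|+1))$ classes in expectation, so it runs in expected polynomial time.

For the sensitivity, the triangle inequality lets us assume that $(P,k)$ and $(P',k')$ are adjacent. We mark the objects of the second instance with a prime. By symmetry, we may assume that $\lambda^*\le\lambda'^*$. By Lemma~\ref{lem:repair}, it suffices to prove that $\E|D\sd D'|=O(1)$. This is clear if $P=P'=\emptyset$. Otherwise let
\[K=H_k(P)\cup(P\sd P').\]
This set has at most $\min(k,k')+1$ points, so it is a reference for both instances. Its cost is $O(v_k(P))$ on both $P$ and $P'$. The two partitions into clusters differ in at most one point, so the sets $F,F'$ of top points satisfy $|F\sd F'|\le2$.

\textbf{The first instance is trivial.} Then $K$ has cost zero on both inputs, and $D=F$. If the second instance is trivial as well, then $D'=F'$. Otherwise $\E|D'\sd F'|=O(1)$ by Lemma~\ref{lem:close}.

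From now on both instances are nontrivial, and we condition on $\xi$.

\textbf{The prices agree.} If $P=P'$, then $S=S'$ and $A=A'$, so $|D\sd D'|\le1$. Otherwise $k=k'$. The priorities $\sigma_i$ are independent of $(Z_i,Z_i')$, and the priorities $\tau_i$ are independent of $(S_i,S_i')$. So Lemma~\ref{lem:promote} and two applications of Lemma~\ref{lem:prune}(c) show that $\E|S_i\sd S_i'|$ and $\E|A_i\sd A'_i|$ are $O(2^{-i})$. Step 4 of \textsc{Draft} makes sense for any two finite sets $S$ and $A$, and changing one element of either changes its result in at most two elements. Hence
\[\E|D\sd D'|\le2\,\E|S\sd S'|+2\,\E|A\sd A'|=O(1).\]

\textbf{The prices differ.} By \eqref{eq:T}, the cost of $K$ on both inputs is $O(T\lambda^*)=O(T\lambda)$, and $\lambda\le\lambda'$. Applying Lemma~\ref{lem:close} to both instances gives
\[\E|D\sd D'|\le\E|D\sd F|+2+\E|D'\sd F'|=O(T).\]
By Lemma~\ref{lem:price}, this case occurs with probability at most $2/T$ over $\xi$. It therefore contributes $O(1)$, which completes the proof.
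\end{proof}

\section{Randomness is necessary}\label{sec:lower}

We construct a space that contains so many copies of a path that a deterministic algorithm must treat two overlapping copies in the same way.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n=2k$ and let $N$ be sufficiently large. Let $\X$ consist of the $n$-element subsets of $\{1,\dots,N\}$, with distance $d(u,v)=|u\setminus v|$, which is half the Hamming distance. A sequence $t_1<\dots<t_{2n-1}$ in $\{1,\dots,N\}$ defines the points
\[p_i=\{t_i,\dots,t_{i+n-1}\},\qquad 1\le i\le n,\]
and $d(p_i,p_j)=|i-j|$. Color the sequence by the set of indices $i$ with $p_i\in C(\{p_1,\dots,p_n\})$.

There are at most $2^n$ colors. By Ramsey's theorem, there is a sequence $t_1<\dots<t_{2n}$ all of whose subsequences of length $2n-1$ have the same color $I$. Let $P=\{p_1,\dots,p_n\}$ and $P''=\{p_2,\dots,p_{n+1}\}$ be the inputs defined by its first and last $2n-1$ elements. Then
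\[C(P)=\{p_i:i\in I\},\qquad C(P'')=\{p_{i+1}:i\in I\}.\]
If $I$ consists of $r$ maximal intervals, these two sets differ in $2r$ points. We get from $P$ to $P''$ by one deletion and one insertion, so one of these two updates changes at least $r$ centers.

It remains to bound $r$ from below. At least $k$ points of $P$ are not centers, and at most $2r\cdot k/(4r)=k/2$ of them are within distance $k/(4r)$ of $C(P)$. Hence $\COST(P,C(P))\ge\frac k2(k/(4r))^z$. Choosing every second point of the path costs $k$. Therefore $\alpha\ge\frac12(k/(4r))^z$, which is the claimed bound. For $k$-center, the cost of $C(P)$ is at least $k/(4r)$ and the optimum is at most $1$.
\end{proof}

\end{document}
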